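\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\hf}{\mathbf f}
\newcommand{\hg}{\mathbf g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
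\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\title{On a \MakeLowercase{$p$}-adic Gross--Zagier formula for $\GL(2)\times\GL(3)$ via Saito--Kurokawa cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ and $g$ be newforms of the same odd squarefree level and of weights $2k$ and $\ell+1$, with $k>\ell$ odd. Then $L(f\otimes\Ad(g),s)$ vanishes at its centre, but the weights are too unbalanced for diagonal cycles on modular curves to exist. Using the Saito--Kurokawa lift of $f$, we construct a Selmer class for $f\otimes\Ad(g)$ coming from an algebraic cycle. We prove that its Bloch--Kato logarithm is a value of the two-variable $p$-adic $L$-function of $f\otimes\Ad(g)$ outside the range of interpolation. We also prove that for every ordinary $g$ the cycles are non-trivial modulo algebraic equivalence for all large $k$, and we give a criterion for their classes to span the Selmer group.
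\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bertolini, Darmon and Prasanna discovered in \cite{BDP} that a $p$-adic Rankin $L$-function, evaluated at weights where the sign of the functional equation has become $-1$, computes Abel--Jacobi images of generalised Heegner cycles. Darmon and Rotger \cite{DR} proved a formula of the same kind for triple products. In their work the $L$-values are interpolated at unbalanced weights, and the cycles exist at balanced weights.

Much less is known in the opposite configuration, where the $L$-values are interpolated at balanced weights and cycles are expected at unbalanced ones. Loeffler and Zerbes point out the lack of such cycles in \cite[\S1.1]{LZ}. Two programmes using Siegel threefolds have been announced. Andreatta, Bertolini, Seveso and Venerucci study triple products through Yoshida lifts and a reciprocity law for $\GSp_4\times\GL_2\times\GL_2$ (see the accounts in \cite[\S1.2]{LZ} and \cite[\S1]{DH}). Ichino and Prasanna \cite{IP} have established the automorphic input for an analogous formula for Rankin--Selberg convolutions, leaving the Abel--Jacobi computation to a sequel.

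In this paper we construct the cycles, prove the formula, and prove non-vanishing theorems for the $L$-series $L(f\otimes\Ad(g),s)$ of degree $6$. The setting is that of Casazza and de Vera-Piquero \cite{CdVP}, who built a one-variable $p$-adic $L$-function from pullbacks of Saito--Kurokawa lifts.

Fix an odd squarefree integer $N\geq1$ and odd integers $k,\ell\geq1$. Let $f\in S_{2k}^{\new}(N)$ and $g\in S_{\ell+1}^{\new}(N)$ be normalised newforms, with Galois representations $V_f$ and $V_g$, and put
\[
V(f,g):=V_f(k)\otimes\Ad(V_g).
\]
The completed $L$-function $\Lambda(f\otimes\Ad(g),s)$ has centre $s=k$. Its sign is $+1$ if $\ell\geq k$ and $-1$ if $\ell<k$ (see \cite[\S1]{CdVP}).

Let $h$ be a form of weight $k+1/2$ in Shimura--Shintani correspondence with $f$, and let $F$ be its Saito--Kurokawa lift. Write $\varpi$ for restriction to $\mathcal H\times\mathcal H\subset\mathcal H_2$, and $\mathcal D$ for the Maass raising operator, normalised as in Section \ref{sec:SK}. For $\ell\geq k$ set
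\[
\mathcal I(h,g):=\frac{\langle\varpi(\mathcal D^{(\ell-k)/2}F),g\times g\rangle}{\langle g,g\rangle^2}.
\]
The following formula is due to Ichino \cite{Ich} for $N=1$ and $\ell=k$, and to Chen \cite{Chen} and Pal--de Vera-Piquero \cite{PdVP} in general.

\begin{theorem}\label{thm:central}
If $\ell\geq k$, there is a non-zero rational number $C(N,k,\ell)$ such that
\[
\Lambda(f\otimes\Ad(g),k)=C(N,k,\ell)\cdot\frac{\langle f,f\rangle}{\langle h,h\rangle}\cdot\langle g,g\rangle^2\cdot|\mathcal I(h,g)|^2 .
\]
\end{theorem}

For $\ell<k$ the central value vanishes, and the Beilinson--Bloch conjecture predicts an algebraic cycle. In Section \ref{sec:cycles} we define a homologically trivial cycle $\Delta_{k,g}$ of codimension $k+\ell$ on a smooth projective variety over $\Q$. The variety is the product of a Kuga--Sato variety over a Siegel threefold and two Kuga--Sato varieties over a modular curve. The form $F$ singles out a copy of $V(f,g)$ in its middle cohomology, and the Abel--Jacobi image of $\Delta_{k,g}$ gives a class
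\[
\kappa(h,g)\in H^1_f(\Q,V(f,g)).
\]

Let $p\geq5$ be a prime not dividing $N$. Denote by $\alpha_f,\beta_f$ and $\alpha_g,\beta_g$ the roots of the Hecke polynomials at $p$, where $\alpha$ is the unit root for an ordinary form. Put $\rho:=\beta_g/\alpha_g$ and
\[
\cE(f,\Ad(g)):=\Bigl(1-\frac{\beta_f}{p^k}\Bigr)\Bigl(1-\frac{\beta_f\rho}{p^k}\Bigr)\Bigl(1-\frac{\alpha_f\rho}{p^k}\Bigr),\qquad
\cE(\Ad(g)):=(1-\rho)\Bigl(1-\frac\rho p\Bigr).
\]
When $g$ is ordinary, these factors are non-zero by the Weil bounds, and the Bloch--Kato logarithm has a distinguished coordinate $\log_p$, defined in \eqref{eq:log}.

Now let $\hf$ and $\hg$ be Hida families of tame level $N$ and trivial tame character, and let $\pmb\Theta$ be a $\Lambda$-adic Shintani lifting of $\hf$ as in \cite[\S5.3]{CdVP}. By a \emph{classical point} $\nu$ we mean a point of the product of the two weight spaces at which $\hf$, $\hg$, $\pmb\Theta$ specialise to the ordinary $p$-stabilisations of forms $f$, $g$, $h$ as above. Here $k$ and $\ell$ lie in fixed odd classes modulo $p-1$. Our main result is the following.

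\begin{theorem}\label{thm:main}
There is a meromorphic function $\cL(\hf,\Ad(\hg))$ of the two weight variables, regular at every classical point $\nu$, such that
\[
\cL(\hf,\Ad(\hg))(\nu)=\frac{\cE(f,\Ad(g))}{\cE(\Ad(g))}\cdot
\begin{cases}
\mathcal I(h,g)&\text{if }\ell\geq k,\\[4pt]
\pm\dfrac{\log_p\kappa(h,g)}{(k-\ell-1)!}&\text{if }\ell<k.
\end{cases}
\]
The sign depends only on $k$, $\ell$ and orientation conventions.
\end{theorem}

\begin{remark}
Let $\mathcal P(\hf,\pmb\Theta)$ be the function of \cite[Proposition 6.1]{CdVP} which interpolates the normalised ratios $\langle f,f\rangle/\langle h,h\rangle$. By Theorem \ref{thm:central}, $\mathcal P(\hf,\pmb\Theta)\cL(\hf,\Ad(\hg))^2$ is the two-variable $p$-adic $L$-function anticipated in \cite[Remark 1.3]{CdVP}. On the line $\ell=k$ it equals $(1-a_p(\hf)/a_p(\hg)^2)^2$ times the function $\cL_p^\circ(\hf,\Ad(\hg))$ of that paper. The substance of Theorem \ref{thm:main} is the case $\ell<k$. It comes from Theorem \ref{thm:AJ}, in which $f$ need not be ordinary.
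\end{remark}

The formula is explicit enough to show that the cycles are non-trivial. In the next statement the level of $f$ may be any divisor of $N$. The classes are defined in this generality, and the sign is still $-1$.

\begin{theorem}\label{thm:nonvanishing}
Let $g\in S_{\ell+1}^{\new}(N)$ be ordinary at a prime $p\geq5$, $p\nmid N$. There is a constant $C$ such that, for every odd $k>\ell$, at least
\[
\frac{\log k}{2\log p}-C
\]
newforms $f$ of weight $2k$ and level dividing $N$ have $\kappa(h,g)\neq0$ for some $h$ attached to $f$. For all large odd $k$, no non-zero multiple of $\Delta_{k,g}$ is algebraically equivalent to zero over $\bar\Q$.
\end{theorem}

This applies, for instance, to every elliptic curve of odd squarefree conductor. In Hida families, a single central value controls infinitely many cycles.

\begin{theorem}\label{thm:selmer}
Let $\nu_0$ be a classical point with $\ell_0\geq k_0$ and $L(f_0\otimes\Ad(g_0),k_0)\neq0$, and choose $\pmb\Theta$ so that $h_0\neq0$. Then $\kappa(h,g)\neq0$ at every classical point with $\ell<k$ that is $p$-adically close enough to $\nu_0$. If moreover $H^1_f(\Q,V(f_0,g_0))=0$, then at all such points $H^1_f(\Q,V(f,g))$ is one-dimensional, spanned by $\kappa(h,g)$.
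\end{theorem}

We end with some comments on the method. The cycle is a component of the Gan--Gross--Prasad diagonal cycle for $\GSp_4\times\GL_2\times\GL_2$ considered in \cite{LZ}, taken at a non-tempered representation. (Saito--Kurokawa families on this group also appear in \cite{BRS}, in connection with factorisation formulae.) Its Abel--Jacobi class is an extension in the cohomology of a Siegel threefold relative to a product of modular curves, and we compute its logarithm by restricting a primitive. This idea is due to Sangiovanni Vincentelli and Skinner \cite{SVS}, who use Eisenstein classes; see also \cite{HKM}. We do not write down the primitive. The ordinary projector only detects Fourier coefficients of index $(n,r,m)$ with $n$ and $m$ close to $0$ in $\Z_p$, and there the differential equation is solved by dividing by a power of $r$.

We do not compute the height of $\Delta_{k,g}$, and we do not interpolate the classes $\kappa(h,g)$ themselves. The copy of $V_f$ in the cohomology of the Siegel variety is identified as a Galois representation; we do not claim that an algebraic correspondence induces this identification.

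\section{Modular forms}

Throughout, $p\geq5$ does not divide $N$, an isomorphism $\C\simeq\C_p$ is fixed, and $L$ is a sufficiently large finite extension of $\Q_p$ with ring of integers $\mathcal O$. The newform $g$ is ordinary at $p$, although Section \ref{sec:cycles} does not use this.

\subsection{$p$-adic modular forms}\label{sec:padic}

A $p$-adic modular form of weight $t$ will mean an element of $H^0(\mathfrak Y,\omega^t)\otimes L$, where $\mathfrak Y$ is the formal ordinary locus of the open curve $Y_0(N)$. Thus poles at the cusps are allowed. The operators $U$, $V$ and the Hecke operators $T_m$ of level $Np$ act on these spaces. Modulo any power of $p$, a high power of $U$ removes the poles. By Hida theory \cite{Hida}, $e_{\ord}=\lim U^{j!}$ therefore projects the space of weight $\ell+1$ onto the finite-dimensional space $M^{\ord}_{\ell+1}(Np)$.

Let $g_\alpha=(1-\beta_gV)g$. Define $\lambda(\xi)$ to be $1-\rho$ times the coefficient of $g_\alpha$ in $e_{\ord}\xi$. Then
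\begin{equation}\label{eq:lambda}
\lambda(g)=1,\qquad\lambda(g_\alpha)=1-\rho,\qquad\lambda\circ T_m=a_m(g_\alpha)\lambda,\qquad\lambda\circ V=\alpha_g^{-1}\lambda .
\end{equation}
In particular $\lambda(\xi)=\langle\xi,g\rangle/\langle g,g\rangle$ for $\xi\in S_{\ell+1}(N)$.

On $M^{\ord}_{\ell+1}(Np)$ we can write $\lambda$ as a finite sum $\sum_iu_ia_{n_i}$, with $u_i\in L$ and $n_i\geq1$. On the completed tensor square of the space of $p$-adic forms of weight $\ell+1$, the functional $\lambda^{(2)}:=\lambda\otimes\lambda$ is then given by
\begin{equation}\label{eq:limit}
\lambda^{(2)}\Bigl(\sum a(n,m)q_1^nq_2^m\Bigr)=\lim_{j\to\infty}\sum_{i,i'}u_iu_{i'}\,a(n_ip^{j!},n_{i'}p^{j!}).
\end{equation}
We use \eqref{eq:limit} as a definition for any double series for which the limit exists. We write $\Xi\sim\Xi'$ if the $(n,m)$-th coefficient of $\Xi-\Xi'$ tends to $0$ as $(n,m)\to(0,0)$ in $\Z_p^2$. Equivalent series have the same image under $\lambda^{(2)}$. If $\Xi$ has bounded coefficients and $\theta_i=q_i\partial/\partial q_i$, then $\theta_i\Xi\sim0$.

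\subsection{Half-integral weight forms and Saito--Kurokawa lifts}\label{sec:SK}

Let $S_{k+1/2}(N)$ be Kohnen's plus space of level $4N$. It has a basis of eigenforms for the Hecke operators away from $N$, each attached to a newform of weight $2k$ and level dividing $N$ \cite{Koh}. Let $h=\sum c(D)q^D$ be an eigenform attached to such a newform $f$. Its Saito--Kurokawa lift (see \cite{EZ,Ibu}) is the Siegel cusp form of weight $k+1$ and level $\Gamma_0^{(2)}(N)$ given by
\begin{equation}\label{eq:SK}
F=\sum A(n,r,m)q_1^n\zeta^rq_2^m,\qquad A(n,r,m)=\sum_{\substack{d\mid(n,r,m)\\(d,N)=1}}d^kc\Bigl(\frac{4nm-r^2}{d^2}\Bigr).
\end{equation}
At a prime $q\nmid N$ it has Hecke polynomial
\begin{equation}\label{eq:hecke}
(T^2-a_q(f)T+q^{2k-1})(T-q^{k-1})(T-q^k).
\end{equation}
We normalise $\mathcal D$ so that, modulo terms involving $\mathrm{Im}(Z)^{-1}$, it multiplies $A(n,r,m)$ by $r^2-4nm$.

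Let $V$ act on expansions by $(q_1,\zeta,q_2)\mapsto(q_1^p,\zeta^p,q_2^p)$. Call an expansion \emph{depleted} if its coefficients vanish whenever $p\mid(n,r,m)$. The next lemma, which should be compared with \cite[Corollary 3.6]{CdVP}, is proved in the Appendix.

\begin{lemma}\label{lem:flat}
There are depleted expansions $F_0$, $F_1$ such that
\[
(1-\alpha_fV)(1-\beta_fV)(1-p^kV)F=F_0+VF_1 .
\]
If $p\mid n$, $p\mid m$ and $p\nmid r$, their coefficients at $(n,r,m)$ are $A(n,r,m)$ and $-p^{k-1}A(n,r,m)$, respectively.
\end{lemma}

For an even integer $s\geq0$ and an expansion $\Phi$, put
\[
\varpi_s(\Phi)=\sum_{n,r,m}r^s\Phi(n,r,m)q_1^nq_2^m .
\]
For any even $s\in\Z$, let $\varpi_s^*(\Phi)$ be the same sum restricted to $p\nmid r$. The coefficient of $q_2$ in $\varpi_s^*(F)$ is
\[
\vartheta_s(h):=\sum_{n\geq1}\Bigl(\sum_{p\nmid r}r^sc(4n-r^2)\Bigr)q^n .
\]
This last definition is linear in $h$, and we use it for all $h\in S_{k+1/2}(N)$.

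\begin{lemma}\label{lem:theta}
The series $\vartheta_s(h)$ is a $p$-adic cusp form of weight $k+1+s$. The series $\varpi_s^*(F)$, and $\varpi_s(F)$ if $s\geq0$, lie in the completed tensor square of the space of such forms. For $s=\ell-k$ we have
\[
\lambda^{(2)}(\varpi_s^*F)=(1-\rho)\,\lambda(\vartheta_s(h)),
\]
and, if $s\geq0$, also $\lambda^{(2)}(\varpi_sF)=\mathcal I(h,g)$.
\end{lemma}

\begin{proof}
The form $\varpi(\mathcal D^iF)$ is nearly holomorphic of weight $k+1+2i$, and of degree at most $i$ in each variable. It is therefore a sum of Shimura--Maass derivatives, of orders $(u,v)$, of tensors $\xi_{uv}$ of holomorphic cusp forms of level $N$. Taking holomorphic parts gives
\[
\sum(r^2-4nm)^iA(n,r,m)q_1^nq_2^m=\sum_{u,v}\theta_1^u\theta_2^v\xi_{uv}.
\]
Expand $r^{2i}$ in powers of $r^2-4nm$ and $4nm$. We see that $\varpi_{2i}(F)$ is a finite sum of tensors of $p$-adic cusp forms of weight $k+1+2i$, and that $\varpi_{2i}(F)\sim\xi_{00}$. Derivatives are orthogonal to $g\times g$, so $\lambda^{(2)}(\xi_{00})=\mathcal I(h,g)$ when $2i=\ell-k$. Since $\varpi_s^*(F)$ is the uniform limit of the series $\varpi_{s+(p-1)p^j}(F)$, the modularity assertions follow.

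Now let $s=\ell-k$ and $\vartheta=\vartheta_s(h)$. By \eqref{eq:SK}, the $(n,m)$-th coefficient of $\varpi_s^*(F)$ is
\[
\sum_{d\mid(n,m),\ (d,Np)=1}d^\ell a_{nm/d^2}(\vartheta)=a_n(T_m\vartheta).
\]
By \eqref{eq:limit} and \eqref{eq:lambda},
\[
\lambda^{(2)}(\varpi_s^*F)=\sum_{i,i'}u_iu_{i'}a_{n_i}(T_{n_{i'}}e_{\ord}\vartheta)=\sum_{i'}u_{i'}a_{n_{i'}}(g_\alpha)\lambda(\vartheta)=(1-\rho)\lambda(\vartheta).\qedhere
\]
\end{proof}

\subsection{Galois representations}\label{sec:galois}

We take $V_f$ and $V_g$ to be the summands of the \'etale cohomology of Kuga--Sato varieties attached to $f$ and $g$ \cite{Scholl}, and write $D(-)=D_{\mathrm{cris}}(-)$. Frobenius $\varphi$ has eigenvalues $\alpha_f,\beta_f$ on $D(V_f)$, and $\omega_f$ spans $\Fil^{2k-1}D(V_f)$. As $N$ is squarefree, $g$ has no complex multiplication, and $\Sym^2V_g$ is irreducible.

The representation $V(f,g)$ is pure of weight $-1$ at every prime. Hence $H^1(\Q_q,V(f,g))=0$ for $q\neq p$, and $H^1_e=H^1_f=H^1_g$ at $p$ \cite{BK}. For $\ell<k$ we put
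\[
a=k-2,\qquad c=\ell-1,\qquad b=a-c=k-\ell-1,\qquad w=2k-1,\qquad S=\Sym^2V_g(-b).
\]
Note that $b$ is odd. We identify $V(f,g)$ with $\Hom(V_f,S)$. The Hodge filtration of $D(S)$ jumps at $k-1-\ell$, $k-1$ and $k-1+\ell$. Consequently, evaluation at $\omega_f$ identifies $D(V(f,g))/\Fil^0$ with $D(S)$.

Let $\eta_g:D(V_g)\to L$ be the functional with $\eta_g(\omega_g)=1$ and $\eta_g\circ\varphi=\beta_g\eta_g$. For $x\in H^1_f(\Q,V(f,g))$ define
\begin{equation}\label{eq:log}
\log_px:=(\eta_g\otimes\eta_g)\bigl(\log_{\mathrm{BK}}(x)(\omega_f)\bigr).
\end{equation}
The functional $\eta_g\otimes\eta_g$ on $D(S)$ has Frobenius eigenvalue
\[
\mu:=p^b\beta_g^2=p^{k-1}\rho .
\]

\section{Saito--Kurokawa cycles}\label{sec:cycles}

In this section and the next we assume $\ell<k$. Unadorned cohomology groups are geometric \'etale cohomology groups with coefficients in $L$.

\subsection{Kuga--Sato varieties}

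Let $M=3N$. Let $X$ be the moduli scheme over $\Z[1/M]$ of principally polarised abelian surfaces with full level $M$ structure, and let $A\to X$ be the universal surface. Let $Y$ classify pairs $(E_1,E_2)$ of elliptic curves with full level $M$ structures having the same Weil pairing. The product $E_1\times E_2$ defines a finite morphism $\iota:Y\to X$. The moduli stacks of level $\Gamma_0^{(2)}(N)$ and $\Gamma_0(N)\times\Gamma_0(N)$ are the quotients of $X$ and $Y$ by finite groups $G_X\supset G_Y$. Put
\[
\cA=A^a\longrightarrow X,\qquad\cB=\iota^*\cA=(E_1\times E_2)^a\longrightarrow Y .
\]
These have dimensions $w$ and $w-1$ over $\Z[1/M]$. We fix a smooth projective toroidal compactification $\bar\cA$ of $\cA$ over $\Z[1/M]$ (see \cite[VI.1]{FC} and \cite{Lan}).

Let $\mathbb V=H^2(A/X)^{\otimes a}$. Then $H^i(X,\mathbb V)$ is the direct summand of $H^{i+2a}(\cA)$ on which multiplication by $n$ on any one factor acts as $n^2$. The same holds for $\cB$, and for de Rham and rigid cohomology. Writing $H_i=H^1(E_i/Y)$, we have
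\[
\iota^*H^2(A/X)=(H_1\otimes H_2)\oplus H^2(E_1/Y)\oplus H^2(E_2/Y).
\]
Let $\pr_{11}$ be the projection to the first summand. Let $\delta$ be half the difference of the trace maps on the other two, with values in $L(-1)$. Then $\pr_{11}^{\otimes c}\otimes\delta^{\otimes b}$ induces
\[
\pr:\iota^*\mathbb V\longrightarrow(\Sym^cH_1\otimes\Sym^cH_2)(-b).
\]
Applying $\pr$, averaging over $G_Y$, and projecting to $V_g\otimes V_g$ and then to $\Sym^2V_g$, we obtain a surjection
\[
\pi_g:H^{w-1}(\cB)\longrightarrow H^2(Y,\iota^*\mathbb V)\longrightarrow S .
\]

\begin{lemma}\label{lem:vanish}
The map $\pi_g\circ\iota^*:H^{w-1}(\cA)\to S$ is zero.
\end{lemma}

\begin{proof}
The map factors through $H^2(X,\mathbb V)$. Suppose it is non-zero on $H^2(X,\mathbb W)$, where $\mathbb W$ is an irreducible constituent of $\mathbb V$. It is then surjective, because $S$ is irreducible. Write the highest weight of $\mathbb W$ as $(u+v,u-v)$, with $u\geq v\geq0$. By \cite[VI.5.5, VI.6.2]{FC}, the Hodge jumps of $H^2(X,\mathbb W)$, after subtracting $k-1$, lie in
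\[
\{-u-1,\ -v,\ v+1,\ u+2\}.
\]
This set must contain $\{-\ell,0,\ell\}$. The presence of $0$ forces $v=0$, that of $-\ell$ forces $\ell=u+1$, and that of $\ell$ forces $u=0$. So $c=0$, $\pr=\delta^{\otimes b}$, and $\mathbb W$ is spanned by an $\mathrm{Sp}_4$-invariant tensor. The element of $\mathrm{Sp}_4$ exchanging the two symplectic planes sends $\delta$ to $-\delta$. As $b$ is odd, $\pr$ kills every invariant tensor, a contradiction.
\end{proof}

By the Kodaira--Spencer isomorphism, $F$ defines a $G_X$-invariant form $\omega_F$ of top degree on $\cA$, normalised by \eqref{eq:omegaF} below. It extends holomorphically to $\bar\cA$ because $F$ is cuspidal.

\begin{lemma}\label{lem:j}
There is a unique Galois-equivariant map $j_h:V_f\to H^w(\bar\cA)$ whose de Rham realisation sends $\omega_f$ to $\omega_F$. Its composite with restriction to $\cA$ is injective, and its composite with pullback to $\cB$ is zero.
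\end{lemma}

\begin{proof}
The image $H$ of $H^w(\bar\cA)$ in $H^w(\cA)$ is the part of weight $w$, so it is Hecke stable. Let $H_F$ be the eigenspace in $H\cap H^3(X,\mathbb V)^{G_X}$ for the Hecke eigenvalues of $F$ away from $Mp$. By the congruence relation (\cite[VII.4]{FC}, \cite{Tay}), the polynomial \eqref{eq:hecke} annihilates geometric Frobenius at $q$ on $H_F$. Purity excludes the eigenvalues $q^{k-1}$ and $q^k$, so the quadratic factor already annihilates it. By Chebotarev's theorem and \cite{BLR}, $H_F\simeq V_f\otimes\Hom_{G_\Q}(V_f,H_F)$. Hence $\omega_F\in\Fil^wD(H_F)$ is the image of $\omega_f$ under an embedding $V_f\to H_F$.

The kernel of $H^w(\bar\cA)\to H$ is the image of the Gysin maps from the boundary divisors. It is a direct summand, since motives for absolute Hodge cycles are semisimple \cite[\S6]{DM}. So the embedding lifts to $H^w(\bar\cA)$. Finally, $V_f$ is irreducible, so a map from $V_f$ which kills $\omega_f$ is zero. This gives uniqueness. It also gives the last assertion, because $\dim\cB<w$.
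\end{proof}

\subsection{The class and the cycle}

Consider the exact sequence of relative cohomology
\begin{equation}\label{eq:relative}
H^{w-1}(\cA)\to H^{w-1}(\cB)\to H^w(\cA,\cB)\to H^w(\cA)\to H^w(\cB).
\end{equation}
By the two lemmas, pulling back along $j_h$ and pushing out along $\pi_g$ gives an extension
\begin{equation}\label{eq:ext}
0\longrightarrow S\longrightarrow\mathbb E\longrightarrow V_f\longrightarrow0 .
\end{equation}

\begin{definition}
We let $\kappa(h,g)\in H^1(\Q,V(f,g))$ be the class of \eqref{eq:ext}, and we set $\kappa(0,g)=0$.
\end{definition}

The representation $\mathbb E$ is a subquotient of $H^w(\cA,\cB)$, so it is de Rham. By Section \ref{sec:galois}, it is crystalline and $\kappa(h,g)\in H^1_f(\Q,V(f,g))$.

Let $B$ be the $c$-th fibre power of the universal elliptic curve of full level $M$, and $\bar B$ its smooth compactification. In each of the last $b$ factors of $\cB$, take the relative divisor $\frac12(E_1\times0-0\times E_2)$. This defines a cycle of codimension $b$ on $\cB$. Push it forward to $\cA\times B^2$, using the proper map $\cB\to B^2$ given by the first $c$ factors, and let $\bar\Delta$ be the closure of the result in $\bar\cA\times\bar B^2$.

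Scholl's projector, Hecke operators and the exchange of the two factors give a correspondence $e$ on $\bar B^2$, with coefficients in $\Q(g)$, which acts on cohomology as the projector onto $\Sym^2V_g$. This summand injects into $H^*(B^2)$. Over $B^2$ the cycle $\bar\Delta$ is supported in $\cA\times B^2$, by properness. Therefore the correspondence $e\circ\bar\Delta$ acts on $H^{w-1}(\bar\cA)$ through a non-zero rational multiple of $\pi_g$ composed with pullback to $\cB$, and as zero in other degrees. Dividing $e\circ\bar\Delta$ by this rational number, we obtain
\[
\Delta_{k,g}\in\mathrm{CH}^{k+\ell}(\bar\cA\times\bar B^2)\otimes\Q(g).
\]

\begin{proposition}\label{prop:cycle}
The cycle $\Delta_{k,g}$ is homologically trivial. The pullback along $j_h$ of its Abel--Jacobi class in $H^1(\Q,\Hom(H^w(\bar\cA),S))$ is $\pm\kappa(h,g)$. If $\kappa(h,g)\neq0$, then no non-zero multiple of $\Delta_{k,g}$ is algebraically equivalent to zero over $\bar\Q$.
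\end{proposition}

\begin{proof}
The cohomology class of a correspondence is determined by its action on cohomology, which is zero by Lemma \ref{lem:vanish}.

The class of $\Delta_{k,g}$ in continuous \'etale cohomology defines a morphism $R\Gamma(\bar\cA_{\bar\Q})\to S[1-w]$ of complexes of Galois modules. Up to sign, the Abel--Jacobi class is the extension given by $H^w$ of its mapping fibre \cite[\S9]{Jannsen}. By the description above, the morphism is pullback to $\cB$ followed by a morphism inducing $\pi_g$. Comparing the two mapping fibres gives the second assertion.

If the cycle is algebraically trivial, then over some number field $K$ its class comes from $H^1(K,H^1(\Gamma)(1))$ for a curve $\Gamma$. The Hodge jumps of $H^1(\Gamma)(1)$ are $-1$ and $0$. Those of $V(f,g)$ are at most $\ell-k\leq-2$ or at least $k-1-\ell\geq1$. So there is no non-zero $G_K$-map $H^1(\Gamma)(1)\to V(f,g)$. Thus $\kappa(h,g)$ vanishes over $K$, and hence over $\Q$.
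\end{proof}

\section{On the $p$-adic Abel--Jacobi image of Saito--Kurokawa cycles}\label{sec:AJ}

We now compute the logarithm of $\kappa(h,g)$ in terms of the Fourier coefficients of $h$.

\begin{theorem}\label{thm:AJ}
Let $\ell<k$, let $g$ be ordinary at $p$, and let $h\in S_{k+1/2}(N)$ be an eigenform attached to $f$. Then
\[
\Bigl(1-\frac{\alpha_f\rho}{p^k}\Bigr)\Bigl(1-\frac{\beta_f\rho}{p^k}\Bigr)\log_p\kappa(h,g)=\pm\,b!\,\Bigl(1-\frac\rho p\Bigr)\lambda\bigl(\vartheta_{\ell-k}(h)\bigr).
\]
\end{theorem}

We first express the left hand side through an overconvergent primitive, and then evaluate the primitive on Fourier expansions.

\subsection{Overconvergent de Rham complexes}

Let $\chi_{12}=(\zeta+10+\zeta^{-1})q_1q_2+\cdots$ be Igusa's cusp form of weight $12$ and level one. It has integral coefficients, and $\varpi(\chi_{12})=12\,\Delta\times\Delta$, where $\Delta$ is the discriminant. Let $W\subset X_{\Z_p}$ be the locus where $\chi_{12}$ and a lift of a power of the Hasse invariant are invertible. Since $\chi_{12}$ is cuspidal, $W$ is the complement of an ample divisor in the minimal compactification, and so it is affine. As $p\geq5$, the special fibre of $\iota^{-1}(W)$ is the whole ordinary locus of $Y$.

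Let $\cC^\bullet$ be the $G_X$-invariant part of the overconvergent de Rham complex of $W$ with coefficients in $H^2_{\dR}(A/X)^{\otimes a}\otimes L$. Let $\cC_Y^\bullet$ be the analogous complex for $\iota^{-1}(W)$ and $G_Y$. Their cohomology groups are direct summands of the rigid cohomology of the special fibres of $\cA|_W$ and $\cB|_{\iota^{-1}(W)}$, with degrees shifted by $2a$.

Division by the canonical subgroup is an overconvergent lift of Frobenius, also near the boundary \cite[Theorem 3.2.15]{Scholze}. It induces endomorphisms $\varphi$ of both complexes. These commute with $\iota^*$, because the canonical subgroup of a product is the product of the canonical subgroups. After inverting $p$, the lift is finite \'etale of degree $p^3$ on the dagger algebra of $W$. Its normalised trace is an endomorphism $\psi$ of $\cC^\bullet$ with $\psi\varphi=1$.

Let $R$ be the $p$-adic completion of $\Z_p[[\zeta-1,q_1,q_2]][1/q_1q_2]$. Mumford's construction with period matrix $\left(\begin{smallmatrix}q_1&\zeta\\\zeta&q_2\end{smallmatrix}\right)$ and level structure $\mu_N^2$ gives an $R$-point of $W/G_X$, since $\chi_{12}$ is a unit in $R$. At $\zeta=1$ it is a product of Tate curves. Elements of $\cC^\bullet$ thus have expansions over $R\otimes L$. They are determined by these expansions, because the special fibre of $W/G_X$ is irreducible.

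On $R$, Frobenius raises $q_1,\zeta,q_2$ to their $p$-th powers. These elements form a $p$-basis of $R/p$, and their logarithmic differentials form a basis of the pullback of $\Omega^1_X$. Hence the trace of Frobenius can be computed on expansions.

The first de Rham cohomology of Mumford's surface has a basis $\omega_1,\omega_2,\eta_1,\eta_2$. Here $\omega_i$ are the canonical differentials, $\eta_i$ span the unit root subspace, and
\begin{equation}\label{eq:GM}
\nabla\omega_1=\eta_1\frac{dq_1}{q_1}+\eta_2\frac{d\zeta}\zeta,\quad
\nabla\omega_2=\eta_1\frac{d\zeta}\zeta+\eta_2\frac{dq_2}{q_2},\quad
\nabla\eta_i=0,\quad\varphi\omega_i=p\omega_i,\quad\varphi\eta_i=\eta_i .
\end{equation}
We have
\begin{equation}\label{eq:omegaF}
\omega_F=F\cdot\Omega,\qquad\Omega:=(\omega_1\wedge\omega_2)^{\otimes a}\,\frac{dq_1}{q_1}\wedge\frac{d\zeta}\zeta\wedge\frac{dq_2}{q_2},\qquad\varphi(\Phi\cdot\Omega)=p^{2k-1}(V\Phi)\cdot\Omega .
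\end{equation}

Let $\tau$ denote $\pr$ followed by taking the coefficient of $\omega_1^c\otimes\omega_2^c$. For $\xi\in\cC^2_Y$ with expansion $\xi_0\,\frac{dq_1}{q_1}\wedge\frac{dq_2}{q_2}$, the series $\tau(\xi_0)$ is the image of $\pr(\xi)$ under the unit root splitting. It is therefore a $p$-adic modular form of weight $\ell+1$ in each variable, and we put
\[
\langle\xi\rangle:=\lambda^{(2)}(\tau(\xi_0)).
\]

\begin{lemma}\label{lem:bracket}
The functional $\langle\,\cdot\,\rangle$ kills exact forms and satisfies $\langle\varphi\xi\rangle=\mu\langle\xi\rangle$. On classes coming from $H^{w-1}_{\dR}(\cB)$ it equals $(\eta_g\otimes\eta_g)\circ\pi_g$. Moreover, $\langle\iota^*G\rangle=0$ for every closed $G\in\cC^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:GM}, for an exact form $\tau(\xi_0)$ has the shape $\theta_1\Xi_1+\theta_2\Xi_2$ with $\Xi_i$ bounded, and so is equivalent to $0$. Frobenius acts on $\tau(\xi_0)$ as $p^{2c+b+2}(V\times V)$, and $p^{2\ell+b}\alpha_g^{-2}=\mu$.

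The same arguments in one variable show that $\lambda$ defines a functional on the de Rham cohomology of $Y_0(N)$ with coefficients in $\Sym^c$. By \eqref{eq:lambda}, this functional factors through $D(V_g)$, has Frobenius eigenvalue $\beta_g$, and sends $\omega_g$ to $1$. It is therefore $\eta_g$, and the K\"unneth formula gives the second sentence.

For the last assertion, regard $G\mapsto\langle\iota^*G\rangle$ as a functional on the middle term of
\[
H^{w-1}_{\rig}(\bar\cA_{\Fp})\longrightarrow H^{w-1}_{\rig}\bigl((\cA|_W)_{\Fp}\bigr)\longrightarrow H^w_{Z,\rig}(\bar\cA_{\Fp}),
\]
where $Z$ is the closed complement. The first term is $H^{w-1}_{\dR}(\bar\cA)$, on which the functional vanishes by Lemma \ref{lem:vanish}. So it factors through a Frobenius-stable subspace of the last term, which has weights at least $w$ \cite{Chi}. Its eigenvalue $\mu$ has weight $w-1$, so it is zero.
\end{proof}

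For an exact form $\xi=\nabla G\in\cC^3$ we may therefore define
\begin{equation}\label{eq:int}
{\textstyle\int}\xi:=\langle\iota^*G\rangle,\qquad\text{and we have}\qquad{\textstyle\int}\varphi\xi=\mu{\textstyle\int}\xi .
\end{equation}

\subsection{The logarithm as an integral}

We need the following form of the comparison theorem. Let $\mathcal Z'\to\mathcal Z$ be a morphism of smooth quasi-projective $\Z_p$-schemes. Then the relative \'etale cohomology of the generic fibres is potentially semistable, and its de Rham module is the relative de Rham cohomology. The specialisation map
\[
H^i_{\dR}(\mathcal Z_{\Q_p},\mathcal Z'_{\Q_p})\longrightarrow H^i_{\rig}(\mathcal Z_{\Fp},\mathcal Z'_{\Fp})
\]
intertwines the Frobenius of $D_{\mathrm{pst}}$ with that of rigid cohomology, and respects the long exact sequences.

This combines three results, each of them functorial at the level of complexes. They are Beilinson's comparison with algebraic Hyodo--Kato cohomology \cite{Bei}; the comparison of the latter with the Hyodo--Kato cohomology of the analytification \cite[Theorem 5.2]{Shao}; and the identification of the overconvergent Hyodo--Kato cohomology of a dagger space with smooth model with the rigid cohomology of its special fibre \cite{CN}. The last one is applied after restricting to the generic fibres of the weak completions.

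Put $P(T)=(1-T/\alpha_f)(1-T/\beta_f)(1-T/p^{k-1})$. Since $\alpha_f\beta_f=p^{2k-1}$,
\begin{equation}\label{eq:Pmu}
P(\mu)=\Bigl(1-\frac{\alpha_f\rho}{p^k}\Bigr)\Bigl(1-\frac{\beta_f\rho}{p^k}\Bigr)(1-\rho).
\end{equation}

\begin{proposition}\label{prop:log}
The form $P(\varphi)\omega_F\in\cC^3$ is exact, and $P(\mu)\log_p\kappa(h,g)=\pm\int P(\varphi)\omega_F$.
\end{proposition}

\begin{proof}
Exactness follows from Lemma \ref{lem:j}, as $P(\varphi)$ kills $D(V_f)$.

Since $\Fil^wD(S)=0$, the class $\omega_f$ has a unique lift $\tilde\omega\in\Fil^wD(\mathbb E)$. Since $S$ and $V_f$ have different weights, there is a unique $\varphi$-equivariant section $\sigma:D(V_f)\to D(\mathbb E)$. The usual description of the Bloch--Kato logarithm of a crystalline extension (see \cite[\S3]{HKM}) is $\log_{\mathrm{BK}}(\kappa(h,g))(\omega_f)=\pm(\tilde\omega-\sigma(\omega_f))$. Applying $P(\varphi)$ gives
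\[
P(\mu)\log_p\kappa(h,g)=\pm(\eta_g\otimes\eta_g)(P(\varphi)\tilde\omega).
\]

By the comparison theorem and Lemma \ref{lem:bracket}, $D(\mathbb E)$ maps $\varphi$-equivariantly to the pushout along $\langle\,\cdot\,\rangle$ of $H^3$ of the mapping fibre of $\iota^*:\cC^\bullet\to\cC^\bullet_Y$. The last assertion of that lemma ensures that $L$ injects into this pushout, and the map is $\eta_g\otimes\eta_g$ on $D(S)$. The class $\tilde\omega$ is represented by $(\omega_F,0)$. If $P(\varphi)\omega_F=\nabla G$, then $P(\varphi)\tilde\omega$ is represented by $(\nabla G,0)$, which is cohomologous to $(0,\pm\iota^*G)$.
\end{proof}

\subsection{Integration of depleted forms}

Identify $\Z_p[[\zeta-1]]$ with the measures on $\Z_p$, so that $\zeta^r$ is the Dirac measure at $r$. Then $\partial=\zeta\,\partial/\partial\zeta$ is multiplication by the variable $r$, and evaluation at $\zeta=1$ is the total mass. An element of $R$ is a series $\sum x_{n,m}q_1^nq_2^m$ whose coefficients are measures. The projector $\varphi\psi$ keeps the terms with $p\mid(n,m)$ and restricts their coefficients to $p\Z_p$.

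By \eqref{eq:GM}, the covariant derivatives along $\theta_1$, $\partial$, $\theta_2$ are $\theta_1+N_1$, $\partial+N_0$, $\theta_2+N_2$, where the $N_i$ are constant, commuting and nilpotent. Lemma \ref{lem:tau} in the Appendix shows that
\begin{equation}\label{eq:tau}
\tau\circ N_1=\tau\circ N_2=0,\qquad
\tau\bigl(N_0^i(\omega_1\wedge\omega_2)^{\otimes a}\bigr)=\begin{cases}\pm b!&\text{if }i=b,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{prop:depleted}
Let $\xi\in\cC^3$ be exact, with expansion $\Phi\cdot\Omega$, where $\Phi=\sum\Phi(n,r,m)q_1^n\zeta^rq_2^m$ is depleted. Then
\[
{\textstyle\int}\xi=\pm\,b!\,\lambda^{(2)}(\varpi^*_{\ell-k}\Phi),
\]
with a sign independent of $\xi$.
\end{proposition}

\begin{proof}
We have $\psi\xi=0$. Applying $1-\varphi\psi$ to any primitive, we obtain a primitive $G$ with $\psi G=0$. Write
\[
G=G_0\frac{dq_1}{q_1}\wedge\frac{dq_2}{q_2}+G_1\frac{d\zeta}\zeta\wedge\frac{dq_2}{q_2}+G_2\frac{dq_1}{q_1}\wedge\frac{d\zeta}\zeta .
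\]
Then $\int\xi=\lambda^{(2)}(\tau(G_0)|_{\zeta=1})$. The coefficient of $q_1^nq_2^m$ in the equation $\nabla G=\xi$ reads
\[
(\partial+N_0)G_{0,n,m}=-\Phi_{n,m}(\omega_1\wedge\omega_2)^{\otimes a}+(n+N_1)G_{1,n,m}+(m+N_2)G_{2,n,m}.
\]
Suppose that $p$ divides $n$ and $m$. All the measures in this equation are then supported on $\Z_p^\times$, and they are bounded independently of $(n,m)$. On such measures $\partial+N_0$ has the bounded inverse $\sum_i(-N_0)^i\partial^{-i-1}$, which commutes with $N_1$ and $N_2$. Apply this inverse, then apply $\tau$, and take total masses. By \eqref{eq:tau},
\[
\tau(G_{0,n,m})\big|_{\zeta=1}=\pm\,b!\sum_{p\nmid r}r^{-b-1}\Phi(n,r,m)+n\,x_{n,m}+m\,y_{n,m},
\]
with $x_{n,m},y_{n,m}\in L$ bounded. As $-b-1=\ell-k$, this says that $\tau(G_0)|_{\zeta=1}\sim\pm b!\,\varpi^*_{\ell-k}(\Phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AJ}]
Let $\xi=P(\varphi)\omega_F$. By \eqref{eq:omegaF} and Lemma \ref{lem:flat}, its expansion is $(F_0+VF_1)\Omega$. Write $\xi=\xi_0+\varphi\xi_1$, where $\xi_0=(1-\varphi\psi)\xi$ and $\xi_1=\psi\xi$. Both forms are exact, and their expansions $F_0\Omega$ and $p^{1-2k}F_1\Omega$ are depleted.

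Put $s=\ell-k$. Lemma \ref{lem:flat} gives $\varpi_s^*F_0\sim\varpi_s^*F$ and $\varpi_s^*F_1\sim-p^{k-1}\varpi_s^*F$. From \eqref{eq:int}, Proposition \ref{prop:depleted} and Lemma \ref{lem:theta} we get
\[
{\textstyle\int}\xi=\pm\,b!\Bigl(1-\frac\mu{p^k}\Bigr)\lambda^{(2)}(\varpi_s^*F)=\pm\,b!\Bigl(1-\frac\rho p\Bigr)(1-\rho)\lambda(\vartheta_s(h)).
\]
Compare this with Proposition \ref{prop:log} and \eqref{eq:Pmu}, and cancel the unit $1-\rho$.
\end{proof}

\section{The $p$-adic $L$-function}

For $\ell\geq k$ the period $\mathcal I(h,g)$ satisfies an identity with the same Euler factors as Theorem \ref{thm:AJ}.

\begin{proposition}\label{prop:interp}
If $\ell\geq k$, then
\[
\Bigl(1-\frac{\alpha_f\rho}{p^k}\Bigr)\Bigl(1-\frac{\beta_f\rho}{p^k}\Bigr)\mathcal I(h,g)=\Bigl(1-\frac\rho p\Bigr)\lambda\bigl(\vartheta_{\ell-k}(h)\bigr).
\]
\end{proposition}

\begin{proof}
Let $s=\ell-k$ and $x=p^s\alpha_g^{-2}=\rho/p^k$. We have $\varpi_s\circ V=p^s(V\times V)\circ\varpi_s$. By Lemma \ref{lem:flat}, $\varpi_sF_0\sim\varpi_s^*F$ and $\varpi_sF_1\sim-p^{k-1}\varpi_s^*F$. Applying $\lambda^{(2)}\circ\varpi_s$ to the identity of that lemma gives
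\[
(1-\alpha_fx)(1-\beta_fx)(1-p^kx)\,\lambda^{(2)}(\varpi_sF)=(1-p^{k-1}x)\,\lambda^{(2)}(\varpi_s^*F).
\]
Now use Lemma \ref{lem:theta} and cancel $1-p^kx=1-\rho$.
\end{proof}

Let $\Lambda=\mathcal O[[1+p\Z_p]]$. Let $\widetilde{\mathcal R}_\hf$ and $\mathcal R_\hg$ be the finite flat $\Lambda$-algebras of \cite[\S5]{CdVP} over which $\pmb\Theta=\sum\mathbf c(D)q^D$ and $\hg$ are defined. By \cite[Proposition 3.3 and Theorem 5.8]{CdVP}, $\pmb\Theta$ specialises at a classical point to
\[
h_\alpha=\alpha_f^{-1}\sum\bigl(c(p^2D)-\beta_fc(D)\bigr)q^D,
\]
where $h=\sum c(D)q^D$ is attached to $f$. One can arrange that $h\neq0$ at any one given point.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $[\,\cdot\,]_\hf$ and $[\,\cdot\,]_\hg$ be the characters of $\Z_p^\times$, with values in $\widetilde{\mathcal R}_\hf$ and $\mathcal R_\hg$, which specialise to $r\mapsto r^k$ and $r\mapsto r^\ell$. In the compact ring $\mathcal R=\widetilde{\mathcal R}_\hf\,\widehat\otimes\,\mathcal R_\hg$ put
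\[
\mathbf t(n)=\sum_{p\nmid r}[r]_\hf^{-1}\mathbf c(4n-r^2)\otimes[r]_\hg .
\]
If $p\mid n$, $p\nmid r$ and $D=4n-r^2$, then $-D$ is a non-zero square modulo $p$. By the Hecke relation \eqref{eq:Tp2}, the $D$-th coefficient of $h_\alpha$ is then $(1-\beta_f/p^k)c(D)$. Let $\mathbf t_\infty(n)\in\mathcal R$ be a limit point of the sequence $\mathbf t(np^{j!})$. At every classical point we have
\[
\mathbf t_\infty(n)(\nu)=\Bigl(1-\frac{\beta_f}{p^k}\Bigr)a_n\bigl(e_{\ord}\vartheta_{\ell-k}(h)\bigr).
\]

By Hida theory \cite{Hida}, the ordinary $\Lambda$-adic cusp forms of tame level $N$ over the weight disc of $\hg$ form a free $\Lambda$-module of finite rank. It is dual to its Hecke algebra, and it specialises to $S^{\ord}_{\ell+1}(Np)$. Since $\Lambda$ is local, the Hecke algebra has a basis of the form $T_{m_1},\dots,T_{m_d}$. The dual basis $\mathbf e_1,\dots,\mathbf e_d$ satisfies $a_{m_i}(\mathbf e_j)=\delta_{ij}$.

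Let $J_i\in\mathrm{Frac}(\mathcal R_\hg)$ be the coefficient of $\hg$ in $\mathbf e_i$. It is regular at classical points, where it gives the coefficient of $g_\alpha$ \cite[Lemma 5.3]{CdVP}. Define
\[
\cL(\hf,\Ad(\hg)):=\sum_{i=1}^d\mathbf t_\infty(m_i)J_i .
\]
Its value at $\nu$ is $(1-\beta_f/p^k)(1-\rho)^{-1}\lambda(\vartheta_{\ell-k}(h))$. The two cases of the theorem follow from Proposition \ref{prop:interp} and Theorem \ref{thm:AJ}.
\end{proof}

\section{Non-vanishing and Selmer groups}

\subsection{Non-vanishing in large weight}

\begin{proof}[Proof of Theorem \ref{thm:nonvanishing}]
We may fix the class of $k$ modulo $p-1$. Let $\lambda_0$ be a multiple of $\lambda$ which maps the integral $p$-adic cusp forms of weight $\ell+1$ onto $\mathcal O$. Put $\mathcal J(h)=\lambda_0(\vartheta_{\ell-k}(h))$. Recall that $\lambda_0\circ U=\alpha_g\lambda_0$, with $\alpha_g$ a unit. So for integral $h$, the reduction of $\mathcal J(h)$ depends only on the reductions of the coefficients $c(D)$ with $p\nmid D$. By Theorem \ref{thm:AJ}, an eigenform with $\mathcal J(h)\neq0$ has $\kappa(h,g)\neq0$.

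\emph{Step 1. There are $k_1$ in the fixed class and $h_1\in S_{k_1+1/2}(N)$, with coefficients in $\Z_{(p)}$, such that $\mathcal J(h_1)$ is a unit.}

Let $h^\circ=q^3-2q^4+\cdots\in S_{19/2}(1)$ be the integral form attached to the Jacobi form $\phi_{10,1}$ of \cite{EZ}. The $p$-adic cusp form $\vartheta=\vartheta_{\ell-k}(h^\circ)=2q+\cdots$ has non-zero reduction $\bar\vartheta$, whose $q$-expansion depends only on the class of $k$. For $u\in M_{k-9}(N)$ we have
\[
u(q^4)h^\circ\in S_{k+1/2}(N),\qquad\vartheta_{\ell-k}\bigl(u(q^4)h^\circ\bigr)=u\vartheta .
\]

Let $\mathcal X$ be the ordinary locus of $X_0(N)$ over $\Fp$, cusps included. It is a tame stack with irreducible affine coarse space, so taking global sections is exact. Cusp forms of weight $\ell+1$ on $\mathcal X$ are sections of $\omega^c\otimes\Omega^1$. The multiples of $\bar\vartheta$ among them are the sections of $\omega^c\otimes\Omega^1(-E)$, for an effective divisor $E$.

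After trivialising $\omega^{p-1}$ by the Hasse invariant, $U$ is the Cartier operator, as one sees on $q$-expansions. The $j$-th power of the Cartier operator sends $t^{p^j-1}dt$ to $dt$ for any local parameter $t$. Once $p^j$ exceeds the multiplicities of $E$, it follows that $U^j$ maps the multiples of $\bar\vartheta$ onto all cusp forms. The reduction $\bar\lambda_0$ is a non-zero $U$-eigenfunctional with non-zero eigenvalue. Hence $\bar\lambda_0(\bar u\bar\vartheta)\neq0$ for some $\bar u\in H^0(\mathcal X,\omega^{k-9})$. After multiplication by a large power of the Hasse invariant, $\bar u$ lifts to a classical form $u$ over $\Z_{(p)}$, of weight $k_1-9$ say. Take $h_1=u(q^4)h^\circ$.

\emph{Step 2. Let $Q=p^{2e}$. For every $k\geq Q(k_1+1)$ in the fixed class there is an integral form $h'\in S_{k+1/2}(N)$ with $h'\equiv h_1(q^Q)\pmod p$.}

Splitting a form according to the class of $D$ modulo $4$ identifies the plus space with a space of vector-valued cusp forms for a two-dimensional Weil representation \cite[\S5]{EZ}. Its image $\mathcal G\subset\GL_2(\Z[\zeta_8,1/2])$ has order dividing $96$. Since $Q\equiv1\pmod8$, the map $(x,y)\mapsto(x^Q,y^Q)$ is $\mathcal G$-equivariant modulo $p$. Averaging over $\mathcal G$ lifts it to an equivariant homogeneous polynomial map of degree $Q$ with $p$-integral coefficients.

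Applied to $h_1$, this map gives a form in the plus space, congruent to $h_1(q^Q)$, of weight $Q(k_1+\frac12)=k'+\frac12$. We have $k'\equiv k_1\pmod{p-1}$ and $k'\leq k$. Multiplying by a power of $E_{p-1}(q^4)$ gives $h'$.

\emph{Step 3. Counting.} Fix $k>\ell$. Let $f_1,\dots,f_e$ be the newforms on whose eigenspaces in $S_{k+1/2}(N)$ the functional $\mathcal J$ is non-zero. Let $T$ be the Hecke operator at $p^2$. Then
\begin{equation}\label{eq:relation}
\mathcal J\circ\prod_{i=1}^e(T-a_p(f_i))=0 .
\end{equation}
Suppose that $k\geq p^{2e}(k_1+1)$, and take $h'$ as in Step 2. Modulo $p$, the operator $T$ sends $\sum c(D)q^D$ to $\sum c(p^2D)q^D$. So $\mathcal J(T^ih')$ is not a unit for $i<e$, whereas $\mathcal J(T^eh')\equiv\mathcal J(h_1)$ is a unit. This contradicts \eqref{eq:relation}, in which the polynomial is monic with integral coefficients. Hence $p^{2e}(k_1+1)>k$, which is the required bound. The last assertion of the theorem follows from Proposition \ref{prop:cycle}.
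\end{proof}

\subsection{Selmer groups of rank one}

\begin{proof}[Proof of Theorem \ref{thm:selmer}]
By Theorems \ref{thm:central} and \ref{thm:main}, $\cL(\hf,\Ad(\hg))$ is non-zero at $\nu_0$, and therefore near $\nu_0$. The first assertion follows from the second case of Theorem \ref{thm:main}.

On a small affinoid neighbourhood of $\nu_0$, the representations $V=V(f,g)$ vary in a family. So do the $G_{\Q_p}$-stable line $V_f^+\subset V_f(k)$ and the $G_{\Q_p}$-stable flag $\Ad_1\subset\Ad_2\subset\Ad(V_g)$ given by ordinarity. Put
\[
\mathcal F^{\mathrm{bal}}=V_f^+\otimes\Ad_2+V_f(k)\otimes\Ad_1,\qquad\mathcal F^{\mathrm{unb}}=V_f^+\otimes\Ad(V_g).
\]
These have rank $3$, and their intersection $\mathcal F'$ has rank $2$. Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$. Let $\Sel(\mathcal F)$ be the kernel of $H^1(G_\Sigma,V)\to H^1(\Q_p,V/\mathcal F)$.

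At a classical point, the graded pieces of $V|_{G_{\Q_p}}$ are crystalline characters of weight $-1$. Each of them has $H^0=H^2=0$ and one-dimensional $H^1$. The pieces with negative Hodge jump make up $\mathcal F^{\mathrm{bal}}$ if $\ell\geq k$, and $\mathcal F^{\mathrm{unb}}$ if $\ell<k$. Hence $H^1_f(\Q,V)$ equals $\Sel(\mathcal F^{\mathrm{bal}})$ in the first case and $\Sel(\mathcal F^{\mathrm{unb}})$ in the second.

The mapping fibre of $R\Gamma(G_\Sigma,V)\to R\Gamma(\Q_p,V/\mathcal F^{\mathrm{bal}})$ is a perfect complex compatible with base change \cite{Nek}. At classical points its $H^1$ is $\Sel(\mathcal F^{\mathrm{bal}})$. This group vanishes at $\nu_0$ by hypothesis, and so it vanishes near $\nu_0$ by semicontinuity. At a nearby point with $\ell<k$, the kernel of
\[
H^1_f(\Q,V)=\Sel(\mathcal F^{\mathrm{unb}})\longrightarrow H^1(\Q_p,\mathcal F^{\mathrm{unb}}/\mathcal F')
\]
is contained in $\Sel(\mathcal F^{\mathrm{bal}})=0$. The target has dimension one and $\kappa(h,g)\neq0$, so $\kappa(h,g)$ spans the source.
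\end{proof}

\begin{remark}
The first hypothesis of Theorem \ref{thm:selmer} holds for $N=1$, $p=11$, $f_0=\Delta E_{10}$ and $g_0=\Delta$. Indeed, both forms are ordinary at $11$, and $F=\chi_{12}$ gives $\mathcal I=12$.

Suppose next that $f_0$ and $g_0$ correspond to elliptic curves of conductor $N$ which are not isogenous over $\bar\Q$, and that the central value of $f_0\otimes\Ad(g_0)$ over some imaginary quadratic field is non-zero. Then both hypotheses hold at all but finitely many primes where the two curves are ordinary, by the case $n=2$ of \cite[Theorem 1.1.1]{LTXZZ}.
\end{remark}

\appendix
\section{Computations from Sections \ref{sec:SK} and \ref{sec:AJ}}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
Since $k$ is odd, the Hecke relation for $h$ at $p$ is
\begin{equation}\label{eq:Tp2}
c(p^2D)+\Bigl(\frac{-D}p\Bigr)p^{k-1}c(D)+p^{2k-1}c(D/p^2)=a_p(f)c(D).
\end{equation}
For $t=(n,r,m)$ put $D=4nm-r^2$ and
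\[
A'(t)=\sum_dd^kc(D/d^2),\qquad A''(t)=\sum_dd^kc\bigl(D/(pd)^2\bigr),
\]
where $d$ runs over the divisors of $t$ prime to $Np$. Then $A'(t)$ is the coefficient of $(1-p^kV)F$ at $t$, and $A''(pt)=A'(t)$. Summing \eqref{eq:Tp2} over $d$ gives
\begin{equation}\label{eq:Aprime}
A'(pt)-a_p(f)A'(t)=-\Bigl(\frac{-D}p\Bigr)p^{k-1}A'(t)-p^{2k-1}A''(t).
\end{equation}
The left hand side in the lemma has coefficients
\[
A^\flat(t)=A'(t)-a_p(f)A'(t/p)+p^{2k-1}A'(t/p^2).
\]
Applying \eqref{eq:Aprime} to $pt$ shows that $A^\flat(p^2t)=0$ for all $t$. This gives the decomposition, where $F_0$ and $F_1$ have coefficients $A^\flat(t)$ and $A^\flat(pt)$ for $p\nmid t$.

For $p\nmid t$ we have $A^\flat(t)=A'(t)=A(t)$. If moreover $p\mid n$ and $p\mid m$, then $-D\equiv r^2$ is a non-zero square modulo $p$, so $A''(t)=0$. Then \eqref{eq:Aprime} gives $A^\flat(pt)=-p^{k-1}A(t)$.
\end{proof}

\begin{lemma}\label{lem:tau}
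The identities \eqref{eq:tau} hold.
\end{lemma}

\begin{proof}
We have $\tau=\tau_0^{\otimes c}\otimes\delta^{\otimes b}$. Here $\tau_0$ is the coefficient of $\omega_1\wedge\omega_2$, and $\pm2\delta$ is the coefficient of $\omega_1\wedge\eta_1$ minus that of $\omega_2\wedge\eta_2$. The $N_i$ act on tensors as derivations.

By \eqref{eq:GM}, the image of $N_1$ on $H^2_{\dR}$ is spanned by $\eta_1\wedge\omega_2$ and $\eta_1\wedge\eta_2$. Both $\tau_0$ and $\delta$ kill these, so $\tau\circ N_1=0$. The case of $N_2$ is symmetric.

Finally, $N_0\omega_1=\eta_2$ and $N_0\omega_2=\eta_1$, so
\[
\exp(xN_0)(\omega_1\wedge\omega_2)=\omega_1\wedge\omega_2+x(\omega_1\wedge\eta_1-\omega_2\wedge\eta_2)+x^2\,\eta_2\wedge\eta_1 .
\]
On this vector $\tau_0$ takes the value $1$ and $\delta$ takes the value $\pm x$. Therefore
\[
\tau\bigl(\exp(xN_0)(\omega_1\wedge\omega_2)^{\otimes a}\bigr)=\pm x^b,
\]
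and comparing coefficients of $x$ completes the proof.
\end{proof}

\end{document}
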